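# ON THE SPECTRAL GAP OF KAC'S RANDOM WALK WITH ARBITRARY ANGLES

Claude

*Autonomous unpublished manuscript*

We study Kac's random walk on $SO(n)$ when the rotation angle has an arbitrary law $\rho$, possibly a point mass. For $n$ above an absolute constant, we show that the spectral gap has exact order $n^{-1}\int\sin^2(2\theta)\,d\rho(\theta)$. In particular, the coordinate rotations by any single angle $\theta\notin\frac{\pi}{2}\mathbb Z$ have a spectral gap. No algebraic or Diophantine condition is needed, so the spectral gap conjecture for compact groups holds for these generators. We deduce that $O(n^2\ln^2 n)$ steps suffice for mixing in transportation cost whenever the walk is not confined to a finite group.

The proof is a renormalization of the angle. It rests on an operator inequality valid for all unitaries that satisfy two commutation relations of plane rotations.

**1. Introduction.** Kac [15] modeled a gas of $n$ particles by a chain that repeatedly picks two coordinates and rotates them. Hastings [12] later used the same moves to sample from the Haar measure $\mathcal H$ on $SO(n)$. For orthonormal $e,f\in\mathbb R^n$, write

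$$X(e,f)=ef^\dagger-fe^\dagger,\qquad R(e,f,\theta)=\exp(\theta X(e,f)),$$

and let $R(i,j,\theta)$ be the case of the $i$th and $j$th coordinate vectors. Given a probability measure $\rho$ on the circle, one step of *Kac's walk with angle law $\rho$* multiplies the current matrix on the left by $R(i,j,\theta)$. Here $(i,j)$ is a uniform ordered pair of distinct indices, and $\theta$ is independent with law $\rho$. The transition operator $K_\rho$ is self-adjoint on $L^2(SO(n))$. We write $K$ when $\rho$ is uniform.

What is known about this walk depends heavily on $\rho$.

- *Uniform angles.* Following work of Janvresse [13], the spectral gap was found to be $(n+2)/(2n(n-1))$ by Carlen, Carvalho and Loss [7] and Maslen [19]. Oliveira [21] proved mixing in transportation cost in $O(n^2\ln n)$ steps. Pillai and Smith [24] obtained this bound in total variation, and Liu [18] and Jiang [14] removed the logarithm.
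- *Angles with a density.* Oliveira's coupling works if the density is bounded below [21], Theorem 4. Comparison with the two-particle problem, as in [7], costs a factor $\inf_{k\ge1}\int(1-\cos k\theta)\,d\rho$.
- *Finitely many angles.* Both methods fail, since the coupling shifts the angle by small amounts and the infimum above is zero.

The last case is the one a computer runs, and it is an instance of a well-known problem. A subgroup of a compact group has a *spectral gap* if, for some finite subset $S$, the operator $\sum_{g\in S}(2-g-g^{-1})$ is bounded below by a positive constant on the space $L^2_0$ of functions with mean zero. The spectral gap conjecture asserts this for every dense subgroup of a compact simple Lie group. Bourgain and Gamburd [6] and Benoist and de Saxcé [4] proved it for generators with algebraic entries. The recent dimension-free gaps of [2, 3] use algebraic or continuously distributed gates. For general dense subgroups, Varjú [27] gives a gap of order $\ln^{-A}r$ at frequency $r$, with $A\le 2$. Even the conjecture of Gamburd, Jakobson and Sarnak [11] for almost every tuple in $SU(2)$ is open, although zero–one laws are known [10, 23].

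We determine the gap of Kac's walk, up to a constant factor, for every $\rho$. Put

$$\sigma(\rho)=\int\sin^2(2\theta)\,d\rho(\theta).$$

This vanishes exactly when all steps are signed permutation matrices.

THEOREM 1 (Main result). *There are absolute constants $n_0$ and $c>0$ such that, for all $n\ge n_0$ and all $\rho$,*

$$1-K_\rho\ \ge\ c\,\sigma(\rho)\,(1-K)$$

*as operators on $L^2(SO(n))$, and*

$$\frac{c\,\sigma(\rho)}{n}\ \le\ 1-\|K_\rho\|_{L^2_0}\ \le\ \frac{(n+2)\,\sigma(\rho)}{n(n-1)}.$$

Thus the rotations $R(i,j,\theta)$ by one fixed angle have a spectral gap whenever they generate an infinite group, uniformly for $\theta$ away from $\frac\pi2\mathbb Z$. This does not follow from [4, 6] by passing to a subgroup or a conjugate. Indeed, the trace of a word in these rotations is a Laurent polynomial in $e^{\sqrt{-1}\theta}$ with algebraic coefficients, equal to $n$ at $\theta=0$. So if $e^{\sqrt{-1}\theta}$ is transcendental, the identity is the only element of the group with algebraic trace.

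Let $D$ be the Riemannian distance induced by the Hilbert–Schmidt inner product. As in [21], let $\tau_{D,2}(\varepsilon)$ be the first time at which the walk, from every initial law, is within $\varepsilon$ of $\mathcal H$ in the $L^2$ transportation cost metric $W_{D,2}$.

THEOREM 2. *There is an absolute constant $C$ such that, for $n\ge n_0$, $\sigma(\rho)>0$ and $0<\varepsilon\le1$,*

$$\tau_{D,2}(\varepsilon)\le C\min\left\{\frac{n^2\ln^2(n/\varepsilon)}{\sigma(\rho)^2},\ \frac{n^3\ln(n/\varepsilon)}{\sigma(\rho)}\right\}.$$

The lower bound of order $n^2$ in [21], Theorem 2, holds for every $\rho$ with the same proof. The first estimate is therefore sharp up to logarithms. For fixed $n$ and finitely supported $\rho$, counting trajectories shows that the second has the right order in $\varepsilon$.

The method also proves the spectral gap conjecture for two larger classes of groups. Part (i) says that every dense group of rotations acquires a gap once extra coordinates and signed permutations are added.

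THEOREM 3. *Let $\Gamma$ be a subgroup of $O(n)$ that contains all signed permutation matrices. Then $\Gamma\cap SO(n)$ has a spectral gap in each of the following cases:*

(i) *for some $2\le k\le n/n_0$, $\Gamma$ contains a dense subgroup of the copy of $SO(k)$ acting on the first $k$ coordinates;*

(ii) *$\Gamma\cap SO(n)$ is dense in $SO(n)$, and $2^{n_0}$ divides $n$.*

All three theorems come from one estimate in a fixed dimension $n_0=2m$. We write $|Z|^2=Z^*Z$ for an operator $Z$, and we use the same letter for a representation and its derivative.

LEMMA 1. *There are $m\ge4$ and $c>0$ with the following property. Let $e_1,\dots,e_m,f_1,\dots,f_m$ be an orthonormal basis of $\mathbb R^{2m}$. Let $\pi$ be a finite-dimensional unitary representation of $SO(2m)$ with $r=\|\pi(X(e_1,f_1))\|>0$. Then, for all $\theta$,*

$$\sum_{i,a}|1-\pi(R(e_i,f_a,\theta))|^2\ \ge\ \frac{c\sin^2(2\theta)}{r^2}\sum_{i,a}|\pi(X(e_i,f_a))|^2 .$$

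The proof has two ingredients. The first is geometric. A palindromic word in $R(e_1,f,\varphi)$ and $R(e_2,f,\varphi)$ is a rotation in a plane through $f$. Such words therefore reproduce the entire family $R(e_i,f_a,\cdot)$ exactly, with a new angle and a new basis $(e_i)$.

The second ingredient, Theorem 4 below, is a contraction. For a well-chosen word, the Laplacian of the new family is on average at most a small multiple of the old Laplacian, plus a multiple of its square. We iterate until the angle has order $1/r$, where Taylor's formula finishes the proof.

Several of the ideas have precedents. Shrinking elements by commutators is the basis of the Solovay–Kitaev algorithm [9]. Kaluba, Kielak and Nowak [16] split the square of a Laplacian according to how pairs of generators overlap. Ozawa [22] bounded the Laplacian of commutators by the square of the Laplacian in elementary matrix groups; his inequality is the closest relative of Theorem 4. Passing from almost invariant vectors to a cocycle is standard [25], and the decomposition in Section 3.2 comes from the theory of tame representations [17]. We also use Thom's almost laws [26].

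Section 2 collects the tools. Section 3 proves the contraction, and Section 4 proves Lemma 1 and Theorem 1. Theorems 2 and 3 are proved in Sections 5 and 6, and Section 7 lists open problems.

**2. Preliminaries.** The letters $c,C$ denote positive absolute constants that may change from line to line.

2.1. *Operators.* For unitaries $g,g_1,\dots,g_k$ we have $|1-g^{-1}|^2=|1-g|^2=2-g-g^{-1}$ and

$$|1-g_1\cdots g_k|^2\le k\sum_{l=1}^k|1-g_l|^2. \tag{1}$$

For $\tau>0$, the function $\Phi_\tau(x)=x/(x+\tau)$ is operator monotone and operator concave on $[0,\infty)$ [5], Chapter V. Hence, for a random positive semidefinite matrix $Z$,

$$\mathbb E[Z]\le Z'\quad\Longrightarrow\quad\mathbb E[\Phi_\tau(Z)]\le\Phi_\tau(Z'). \tag{2}$$

2.2. *Words and cocycles.* Let $F$ be the free group on $\alpha,\beta$, and let $|w|$ denote word length. A *cocycle* for a unitary representation is a map $\mathbf b$ into the Hilbert space with $\mathbf b(\gamma\gamma')=\mathbf b(\gamma)+\gamma\mathbf b(\gamma')$.

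Thom [26] proved that, for every $d$ and $\varepsilon>0$, some nontrivial word takes values within $\varepsilon$ of the identity, in operator norm, on all of $U(d)\times U(d)$. Fix such a word $w_0$ for $d=3$ and $\varepsilon=1/4$. Testing on scalars shows that $w_0\in[F,F]$. Put $u_0=w_0(\alpha^4,\beta^4)$.

LEMMA 2. *For every $\eta>0$ there is a nontrivial $u\in[F,F]$ with the following property. If $\|1-u_0\|\le1/4$ in a unitary representation of $F$, and $\mathbf b$ is a cocycle with $\|\mathbf b(\alpha)\|,\|\mathbf b(\beta)\|\le1$, then $\|\mathbf b(u)\|^2<\eta|u|^{-2}$.*

PROOF. Given $u_k\ne1$, choose $\gamma\in\{\alpha,\beta\}$ that does not commute with $u_k$. Then $u_k'=\gamma u_k\gamma^{-1}$ does not commute with $u_k$ either, because maximal cyclic subgroups of $F$ are malnormal. Put $u_{k+1}=(u_k'u_k)^{-1}u_ku_k'$.

Then $|u_k|\le8^k|u_0|$. Also $\|1-u_{k+1}\|\le2\|1-u_k\|^2$, so $\|1-u_k\|\le2^{-2^k-1}$. Finally,

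$$\|\mathbf b(u_{k+1})\|=\|(u_k-1)\mathbf b(u_k')-(u_k'-1)\mathbf b(u_k)\|\le 2^{-2^k}(|u_k|+1).$$

Take $u=u_k$ with $k$ large. □

**3. From commutation relations to contraction.** Let $I$ and $A$ be disjoint sets with $m$ elements each. In this section $i,j,k$ are distinct elements of $I$, and $a,b,b'$ are distinct elements of $A$.

DEFINITION 1. A *Kac system* of size $m$ is a family of unitaries $g_{ia}$ on a Hilbert space such that:

(R1) $g_{ia}$ commutes with $g_{jb}$;

(R2) $g_{ia}g_{jb}^{\epsilon}$ commutes with $g_{ib}g_{ja}^{\epsilon}$, for $\epsilon=\pm1$.

Its *Laplacian* $L$ is the average of the operators $|1-g_{ia}|^2$. For $w\in F$, we let $L_w$ be the average of $|1-w(g_{ia}^{\pm1},g_{ja}^{\pm1})|^2$ over $i,j,a$ and the two independent signs.

By (1), $L_w\le|w|^2L$. For a suitable word much more is true.

THEOREM 4. *Let $\eta>0$, and let $u$ be the word from Lemma 2. If $m$ is large enough, every Kac system of size $m$ satisfies*

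$$L_u\le\eta|u|^{-2}L+m^2L^2 .$$

The proof occupies the rest of this section. A sequence of counterexamples yields a cocycle. We show that, apart from a commutative piece, this cocycle takes values in three-dimensional representations, so that Lemma 2 applies.

3.1. *A limiting cocycle.* Suppose that for infinitely many $m$ there are a Kac system and a vector $f$ with

$$\langle L_uf,f\rangle>\eta|u|^{-2}\langle Lf,f\rangle+m^2\|Lf\|^2.$$

Scale $f$ so that $\langle Lf,f\rangle=1$. Then $m^2\|Lf\|^2\le|u|^2$.

Let $\Sigma_m$ be the product of the groups of signed permutations of $I$ and of $A$. It acts on the group presented by (R1) and (R2). Permutations move indices, and the sign change $s_p$ at an index $p$ inverts the generators that involve $p$. Induce the representation to the semidirect product with $\Sigma_m$, and replace $f$ by $|\Sigma_m|^{-1/2}\sum_{\varsigma\in\Sigma_m}\varsigma f$. This changes none of the three terms above, so we may assume that $\Sigma_m$ acts unitarily and fixes $f$.

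Put $\mathbf b(\gamma)=\gamma f-f$. Then $\mathbf b$ vanishes on $\Sigma_m$, and by symmetry

$$\|\mathbf b(g_{ia})\|=1,\qquad\|\mathbf b(u(g_{ia},g_{ja}))\|^2\ge\eta|u|^{-2}. \tag{3}$$

Let $h_{ia}=\mathbf b(g_{ia})+\mathbf b(g_{ia}^{-1})=-|1-g_{ia}|^2f$. The inner products

$$x_0=\|h_{ia}\|^2,\quad x_1=\langle h_{ia},h_{ib}\rangle,\quad x_2=\langle h_{ia},h_{ja}\rangle,\quad x_3=\langle h_{ia},h_{jb}\rangle$$

are real and independent of the indices. They satisfy

$$x_0+(m-1)(x_1+x_2)+(m-1)^2x_3=m^2\|Lf\|^2\le|u|^2 .$$

Here $x_0\le4$, and $x_3\ge0$ because commuting positive operators have a positive product. Expanding $\|\sum_ah_{ia}\|^2$ and $\|\sum_ih_{ia}\|^2$ gives $x_1,x_2\ge-4/(m-1)$. It follows that $x_1,x_2,x_3\to0$ as $m\to\infty$.

Now take an ultraproduct over $m$. The sets $I$ and $A$ become countably infinite. We obtain a Hilbert space $\mathcal V$ carrying unitaries $g_{ia}$ that satisfy (R1) and (R2), and a compatible action of the group $\Sigma$ of finitary signed permutations. We also obtain a cocycle $\mathbf b$, vanishing on $\Sigma$, for which (3) holds and *the vectors $h_{ia}$ are mutually orthogonal*.

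If $\gamma$ and $\gamma'$ commute, then $(\gamma-1)\mathbf b(\gamma')=(\gamma'-1)\mathbf b(\gamma)$. Take the inner product of the two sides, and use $(\gamma^{-1}-1)\mathbf b(\gamma)=-\mathbf b(\gamma)-\mathbf b(\gamma^{-1})$. This gives

$$\|(\gamma-1)\mathbf b(\gamma')\|^2=\langle\mathbf b(\gamma')+\mathbf b(\gamma'^{-1}),\ \mathbf b(\gamma)+\mathbf b(\gamma^{-1})\rangle. \tag{4}$$

Write $v_{ia}=\mathbf b(g_{ia})$, and abbreviate

$$G=g_{ia}g_{jb},\qquad H=g_{ib}g_{ja}.$$

By (4) and (R1), $g_{jb}$ fixes $v_{ia}$. Hence $\mathbf b(H)=v_{ib}+v_{ja}$ and $\mathbf b(H)+\mathbf b(H^{-1})=h_{ib}+h_{ja}$, and similarly for $G$. Applying (4) to $G$ and $H$, we obtain

$$g_{jb}v_{ia}=v_{ia},\qquad G(v_{ib}+v_{ja})=v_{ib}+v_{ja}. \tag{5}$$

3.2. *Supports.* For a finite set $S\subset I\cup A$, let $\mathcal V_S$ be the space of vectors fixed by all elements of $\Sigma$ that act trivially on $S$, signs included. Let $P_S$ be the orthogonal projection onto $\mathcal V_S$. We have

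$$P_S\mathcal V_T\subset\mathcal V_{S\cap T}. \tag{6}$$

To see this, note that $P_Sx$ is the limit of the averages of $\varsigma x$ over larger and larger finite groups of signed permutations $\varsigma$ acting trivially on $S$. If $x\in\mathcal V_T$, then $\varsigma x\in\mathcal V_{\varsigma T}$. A given element of $\Sigma$ acting trivially on $S\cap T$ acts trivially on $\varsigma T$ for all but a vanishing fraction of the $\varsigma$. It therefore fixes the limit.

Let $\mathcal E_S$ be the orthogonal complement in $\mathcal V_S$ of all $\mathcal V_{S'}$ with $S'\subsetneq S$. By (6), the spaces $\mathcal E_S$ are mutually orthogonal, and $\mathcal V_T=\bigoplus_{S\subset T}\mathcal E_S$. We write $\mathcal E_{ia}$ for $\mathcal E_{\{i,a\}}$, and so on.

If vectors $\xi_{ia}\in\mathcal V_{ia}$ are permuted according to their indices, then (6) also gives

$$\langle\xi_{ia},\xi_{ib}\rangle=\|P_i\xi_{ia}\|^2,\qquad\langle\xi_{ia},\xi_{ja}\rangle=\|P_a\xi_{ia}\|^2. \tag{7}$$

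DEFINITION 2. A family $\xi=(\xi_{ia})$ is *admissible* if:

(a) $\xi_{ia}\in\mathcal E_{ia}$, permutations act on the family through its indices, and $s_i\xi_{ia}=s_a\xi_{ia}$;

(b) $g_{jb}\xi_{ia}=\xi_{ia}$;

(c) $G(\xi_{ib}+\xi_{ja})=\xi_{ib}+\xi_{ja}$.

The admissible families form a Hilbert space $\mathcal M$, with norm $\|\xi_{ia}\|$.

The family $v$ is admissible. Indeed, $v_{ia}\in\mathcal V_{ia}$ and $s_iv_{ia}=s_av_{ia}=\mathbf b(g_{ia}^{-1})$. So $2P_iv_{ia}=P_ih_{ia}$, which is zero by (7). Likewise $P_av_{ia}=0$. The remaining conditions are (5).

3.3. *The action on admissible families.* The example to keep in mind is $\xi_{ia}=X(e_i,f_a)$, with $g_{ia}$ acting as conjugation by $R(e_i,f_a,\varphi)$. There the operators $\mathsf c$ and $\mathsf d$ below are $\cos\varphi$ and $|\sin\varphi|$.

Define

$$(\mathsf s\xi)_{ia}=s_i\xi_{ia},\qquad(\mathsf t\xi)_{ia}=g_{ia}\xi_{ia}.$$

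Conjugating (c) by $s_is_j$ shows that $\mathsf s$ is a unitary involution of $\mathcal M$.

We check that $\zeta=\mathsf t\xi$ is admissible. Condition (b) follows from (R1). Condition (c) follows from (R2), since $\zeta_{ib}+\zeta_{ja}=H(\xi_{ib}+\xi_{ja})$. In (a), only $\zeta_{ia}\in\mathcal E_{ia}$ needs proof. The vector $x=\xi_{ia}+\xi_{jb}$ is fixed by $H$, and $y=\xi_{ib}+\xi_{ja}$ is fixed by $G$. By (7),

$$2\|P_i\zeta_{ia}\|^2+2\|P_a\zeta_{ia}\|^2=\langle Gx,Hy\rangle=\langle x,y\rangle=0.$$

So $\mathsf t$ is an isometry of $\mathcal M$. It is unitary, with inverse $\mathsf{sts}$.

LEMMA 3. *There are a self-adjoint contraction $\mathsf c$ of $\mathcal M$, commuting with $\mathsf s$, and linear maps $Y_{pq}:\mathcal M\to\mathcal E_{pq}$, for distinct $p,q$ both in $I$ or both in $A$, with the following properties. Writing $\mathsf d=(1-\mathsf c^2)^{1/2}$, we have $Y_{qp}=Y_{pq}\mathsf s$, $\|Y_{pq}\xi\|=\|\mathsf d\xi\|$, and*

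$$g_{ia}\xi_{ib}=(\mathsf c\xi)_{ib}+Y_{ab}\xi,\qquad g_{ia}^{-1}\xi_{ib}=(\mathsf c\xi)_{ib}+Y_{ba}\xi, \tag{8}$$

$$g_{ia}Y_{ba}\xi=(\mathsf d^2\xi)_{ib}-Y_{ab}\mathsf c\xi,\qquad g_{ia}^{-1}Y_{ab}\xi=(\mathsf d^2\xi)_{ib}-Y_{ba}\mathsf c\xi. \tag{9}$$

*The same formulas hold with the roles of $I$ and $A$ exchanged; for instance, $g_{ia}\xi_{ja}=(\mathsf c\xi)_{ja}+Y_{ij}\xi$.*

PROOF. Condition (c) can be written as

$$g_{ia}\xi_{ib}+g_{ia}\xi_{ja}=g_{jb}^{-1}\xi_{ib}+g_{jb}^{-1}\xi_{ja}.$$

The first term lies in $\mathcal V_{iab}$. It is orthogonal to $\mathcal V_{ia}$, because $g_{ia}$ commutes with $P_{ia}$. The same reasoning applies to the other terms. So the four terms can have nonzero components in $\mathcal E_S$ only for the following sets $S$, respectively:

$$b,\ ib,\ ab,\ iab;\qquad j,\ ja,\ ij,\ ija;\qquad i,\ ib,\ ij,\ ijb;\qquad a,\ ja,\ ab,\ jab.$$

Every singleton and every triple appears only once, so those components vanish. Every pair appears once on each side, so the two components agree.

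Define $(\mathsf c\xi)_{ib}$ and $Y_{ab}\xi$ as the two components of $g_{ia}\xi_{ib}$, and define $Y_{ij}\xi$ as the $ij$-component of $g_{ia}\xi_{ja}$. By permutation symmetry, each depends only on the indices displayed. Since $g_{ia}^{-1}\xi_{ib}=s_ag_{ia}\xi_{ib}$, the vectors $g_{ia}^{\pm1}\xi_{ib}$ have the same $ib$-component. The same holds with $I$ and $A$ exchanged. Comparing components now gives (8) and its exchanged form.

Applying $s_i$ to the first identity in (8) and comparing with the second gives $\mathsf{sc}=\mathsf{cs}$ and $Y_{ba}=Y_{ab}\mathsf s$. In the same way $Y_{ji}=Y_{ij}\mathsf s$.

We must show that $\mathsf c\xi$ is admissible. Condition (a) holds because $s_is_bs_a$ fixes $g_{ia}\xi_{ib}$. For (b), note that $g_{jb'}$ fixes $g_{ia}\xi_{ib}$. Let $a\to\infty$. The vectors $Y_{ab}\xi$ are orthogonal and bounded, so they tend weakly to zero. Hence $g_{jb'}$ fixes $(\mathsf c\xi)_{ib}$.

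For (c), observe that $Gg_{kb'}$ commutes with $g_{ib'}g_{ka}$ and fixes $\xi_{ib}+\xi_{ja}$. It therefore fixes

$$g_{ib'}g_{ka}(\xi_{ib}+\xi_{ja})=x+y,$$

where $x=(\mathsf c\xi)_{ib}+(\mathsf c\xi)_{ja}$ and $y=Y_{b'b}\xi+Y_{kj}\xi$. Since $g_{kb'}$ fixes $x$, we get $\langle x+y,x\rangle=\langle x+y,Gx\rangle$. Let $k,b'\to\infty$, so that $y\to0$ weakly. Then $\|x\|^2=\langle x,Gx\rangle$, which means $Gx=x$.

By (8),

$$\langle\mathsf c\xi,\zeta\rangle=\langle g_{ia}\xi_{ib},\zeta_{ib}\rangle=\langle\xi_{ib},g_{ia}^{-1}\zeta_{ib}\rangle=\langle\xi,\mathsf c\zeta\rangle,$$

and $\|\mathsf c\xi\|^2+\|Y_{pq}\xi\|^2=\|\xi\|^2$. Finally, (9) follows by applying $g_{ia}$ to the second identity in (8) and $g_{ia}^{-1}$ to the first. □

LEMMA 4. *We have $\mathsf{cd}(\mathsf t-1)=0$.*

PROOF. For $\zeta\in\mathcal M$, put $Z\zeta=Y_{ba}\zeta+Y_{ji}\zeta$. By (9), both $g_{ia}Z\zeta$ and $g_{jb}^{-1}Z\zeta$ equal

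$$(\mathsf d^2\zeta)_{ib}+(\mathsf d^2\zeta)_{ja}-Y_{ab}\mathsf c\zeta-Y_{ij}\mathsf c\zeta .$$

So $G$ fixes $Z\zeta$.

Next compute $H\xi_{ia}$ from (8) and (9), applying the two factors of $H$ in either order. The results are

$$(\mathsf c^2\xi)_{ia}+(\mathsf d^2\xi)_{jb}+Y_{ba}\mathsf c\xi-Y_{ij}\mathsf c\xi\quad\text{and}\quad(\mathsf c^2\xi)_{ia}+(\mathsf d^2\xi)_{jb}+Y_{ji}\mathsf c\xi-Y_{ab}\mathsf c\xi .$$

Read the $ab$-component from the first expression and the $ij$-component from the second. This gives

$$H\xi_{ia}=(\mathsf c^2\xi)_{ia}+(\mathsf d^2\xi)_{jb}+Z\mathsf c\xi.$$

On the first two terms $G$ acts through $\mathsf t$, and it fixes the third. Comparing the $ab$-components of $GH\xi_{ia}$ and $HG\xi_{ia}=H(\mathsf t\xi)_{ia}$ gives $Y_{ba}\mathsf c\xi=Y_{ba}\mathsf{ct}\xi$. The lemma follows, since $\|Y_{ba}\zeta\|=\|\mathsf d\zeta\|$. □

3.4. *Proof of Theorem 4.* Let $F$ act on $\mathcal V$ through $\alpha=g_{ia}$ and $\beta=g_{ja}$. Split $\mathcal M=\mathcal M_0\oplus\mathcal M_1$, where $\mathcal M_0=\ker(\mathsf{cd})$. Taking adjoints in Lemma 4 shows that $\mathsf t=1$ on $\mathcal M_1$. Thus $\mathsf c,\mathsf s,\mathsf t$ preserve both summands.

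For $l=0,1$, let $\mathcal K_l$ be the closure of the set of vectors

$$\xi_{ia}+\zeta_{ja}+Y_{ij}\omega\qquad(\xi,\zeta,\omega\in\mathcal M_l).$$

These two spaces are orthogonal, and they are $F$-invariant by Lemma 3. Their sum contains $v_{ia}$ and $v_{ja}$, and hence all of $\mathbf b(F)$.

Consider first $\mathcal M_0=\ker\mathsf d\oplus\ker\mathsf c$. If $\mathsf d\zeta=0$, then $Y_{ij}\zeta=0$ and $\alpha^2\zeta_{ja}=\zeta_{ja}$. If $\mathsf c\zeta=0$, then $\alpha\zeta_{ja}=Y_{ij}\zeta$ and $\alpha^2\zeta_{ja}=(\mathsf s\zeta)_{ja}$. So on $\mathcal K_0$, the operator $\alpha^4$ preserves the first of the three summands and is the identity on the other two. Likewise $\beta^4$ acts only on the second summand. Therefore $\alpha^4$ and $\beta^4$ commute, and $u_0=1$ on $\mathcal K_0$.

On $\mathcal M_1$, the operator $\mathsf d$ has dense range. Hence $(\xi,\zeta,\mathsf d\omega)\mapsto\xi_{ia}+\zeta_{ja}+Y_{ij}\omega$ extends to a unitary map from $\mathcal M_1^3$ onto $\mathcal K_1$. In these coordinates Lemma 3 reads

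$$\alpha=\begin{pmatrix}1&0&0\\0&\mathsf c&\mathsf{ds}\\0&\mathsf d&-\mathsf{cs}\end{pmatrix},\qquad\beta=\begin{pmatrix}\mathsf c&0&\mathsf d\\0&1&0\\ \mathsf{ds}&0&-\mathsf{cs}\end{pmatrix}.$$

The entries lie in the commutative $C^*$-algebra generated by $\mathsf c$ and $\mathsf s$. Each character of this algebra sends $\alpha,\beta$ to elements of $U(3)$. By the choice of $w_0$, we have $\|1-u_0\|\le1/4$ on $\mathcal K_1$.

Lemma 2, applied on $\mathcal K_0\oplus\mathcal K_1$, now gives $\|\mathbf b(u)\|^2<\eta|u|^{-2}$. This contradicts (3). □

**4. Analysis of Kac's random walk.**

4.1. *Definitions.* Fix $\eta=2^{-12}$, the corresponding word $u$, and an even $m\ge4$ for which Theorem 4 holds. Put $n_0=2m$. These are all absolute.

Let $\pi$, $r$ and $f_1,\dots,f_m$ be as in Lemma 1. All the $X(e,f)$ are conjugate under $SO(2m)$, so all the $\pi(X(e,f))$ have norm $r$. Moreover $r\ge1$, because their eigenvalues lie in $\sqrt{-1}\,\mathbb Z$.

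Let $B=(e_1,\dots,e_m)$ be any orthonormal basis of the orthogonal complement of the $f_a$, and let $\varphi$ be an angle. Then

$$g_{ia}=\pi(R(e_i,f_a,\varphi))$$

is a Kac system. Relation (R1) is clear. For (R2), write $X_{ia}=X(e_i,f_a)$. Then

$$[X_{ia},X_{ib}]=X(f_b,f_a)=-[X_{jb},X_{ja}],\qquad[X_{ia},X_{ja}]=X(e_j,e_i)=-[X_{jb},X_{ib}].$$

So $X_{ia}+X_{jb}$ commutes with $X_{ib}+X_{ja}$. Replacing $e_j$ by $-e_j$ gives the case $\epsilon=-1$.

We denote the operators of Definition 1 by $L(\varphi,B)$ and $L_w(\varphi,B)$. The operator

$$\Omega=\sum_{i,a}|\pi(X_{ia})|^2$$

does not depend on $B$.

4.2. *Changing the angle.* For $w\in F$, let

$$z_w=w(\alpha,\beta)\,w(\alpha^{-1},\beta^{-1})^{-1}.$$

This is $w$ followed by its letters in reverse order. Let $z_w(\varphi)\in SO(3)$ be its value at $\alpha=R(1,3,\varphi)$, $\beta=R(2,3,\varphi)$. Let $\psi_w(\varphi)\in[0,\pi]$ be the angle of this rotation.

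LEMMA 5. *For all $w$, $\varphi$ and $B$, there is a random basis $B'$ such that*

$$\mathbb E[L(\psi_w(\varphi),B')]\le4L_w(\varphi,B).$$

PROOF. Take $\alpha=R(e_1,f_a,\varphi)$ and $\beta=R(e_2,f_a,\varphi)$. Conjugation by the reflection $s$ along $f_a$ inverts both. Hence $z_w=(wsw^{-1})s$ is the product of the reflections along $wf_a$ and $f_a$. It follows that

$$z_w=R(y_1e_1+y_2e_2,\,f_a,\,\psi_w(\varphi)),$$

where the unit vector $(y_1,y_2)$ depends only on $w$ and $\varphi$. Replacing $(e_1,e_2)$ by $(e_2,-e_1)$, we get

$$z_w(\beta,\alpha^{-1})=R(y_1e_2-y_2e_1,\,f_a,\,\psi_w(\varphi)).$$

The vectors $y_1e_1+y_2e_2$ and $y_1e_2-y_2e_1$ are an orthonormal basis of the plane of $e_1,e_2$, and they do not depend on $a$.

Apply a uniformly random signed permutation to $B$, and perform this replacement in each of the $m/2$ consecutive pairs. The resulting basis $B'$ satisfies $\mathbb E[L(\psi_w(\varphi),B')]=L_{z_w}(\varphi,B)$. By (1), this is at most $4L_w(\varphi,B)$. □

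Combine Lemma 5 with Theorem 4 and (1). For every integer $1\le q\le16|u|$, we obtain

$$\mathbb E[L(q\psi_u(\varphi),B')]\le\tfrac14L(\varphi,B)+C_0L(\varphi,B)^2, \tag{23}$$

where $C_0=2^{10}|u|^2m^2$.

4.3. *Reaching a prescribed scale.* The multiplier $q$ lets us control where the iteration ends.

LEMMA 6. *Let $r\ge1$ and $\operatorname{dist}(\theta,\frac\pi2\mathbb Z)\ge\pi/8$. There are a word $w$ with $|w|\le C$ and integers $1\le q_0,\dots,q_{J-1}\le16|u|$ such that the angles*

$$\varphi_0=\psi_w(\theta),\qquad\varphi_{t+1}=q_t\psi_u(\varphi_t)$$

*satisfy $c/r\le\varphi_J\le1/r$.*

PROOF. The word $z_u$ is nontrivial and has length $2|u|$. The matrix $z_u(\varphi)$ is a Laurent polynomial in $e^{\sqrt{-1}\varphi}$ of degree at most $2|u|$. Its top coefficient is a product of rank-one projections onto the vectors $(1,0,\pm\sqrt{-1})$ and $(0,1,\pm\sqrt{-1})$, one for each letter. Two of these vectors are orthogonal only when they correspond to mutually inverse letters. So the top coefficient is nonzero.

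Consequently $z_u(\varphi)-\mathrm{id}$ vanishes at $\varphi=0$ to some order $p\le4|u|$. Also $p\ge2$, because $z_u\in[F,F]$. Put $y(x)=-\ln\psi_u(e^{-x})$. There are then constants $\kappa$ and $x_0\ge0$ with

$$|y(x)-px-\kappa|\le0.1\qquad(x\ge x_0).$$

Call a closed interval of length $1/p$ a *window*. The translates of a window $[x',x'+1/p]$ by $\ln q$, for $p\le q\le4p$, cover $[x'+\ln p,\,x'+\ln4p]$. Define its *predecessor* to be the window

$$\{x:\ px+\kappa-x'-\ln p\in[0.1,1.1]\}.$$

Since $p\ge2$, there is $x_1>x_0$ such that the predecessor lies in $[x_0,x'-1]$ whenever $x'\ge x_1$. In that case, as $\ln4>1.2$, every $x$ in the predecessor has $y(x)-\ln q\in[x',x'+1/p]$ for some integer $p\le q\le4p$.

Start from the window with $x'=x_0+\ln r$, and take predecessors until the left endpoint is below $x_1$. We end with a window contained in $[x_0,x_1+1]$. It remains to find $w$ of bounded length with $-\ln\psi_w(\theta)$ in this window.

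The rotations $R(1,3,\theta)$ and $R(2,3,\theta)$ have perpendicular axes and a common order different from $1,2,4$. No proper closed subgroup of $SO(3)$ contains such a pair. In $O(2)$, all elements of order greater than two share an axis. In the polyhedral groups, no two threefold axes and no two fivefold axes are perpendicular. So the two rotations generate a dense subgroup.

By the proof of Lemma 5, $\psi_w(\theta)$ is twice the angle through which $w$ moves the third coordinate vector, provided the latter angle is at most $\pi/2$. Hence the values $\psi_w(\theta)$ are dense in $[0,\pi]$. Finitely many open intervals suffice for every window in $[x_0,x_1+1]$ to contain one of them. Each $\psi_w$ is continuous, and $\theta$ ranges over a compact set. So finitely many words suffice. □

4.4. *Proof of Lemma 1.* Assume first that $\operatorname{dist}(\theta,\frac\pi2\mathbb Z)\ge\pi/8$, and take the angles $\varphi_t$ from Lemma 6. Lemma 5 gives a random basis $B_0$ with

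$$\mathbb E[L(\varphi_0,B_0)]\le CL(\theta,B).$$

Given $B_t$, let $B_{t+1}$ be the random basis in (23). Write $L_t=L(\varphi_t,B_t)$.

For $x\ge0$ and $\tau>0$, we have

$$\Phi_{\tau/2}(x/4+C_0x^2)\le(1+4C_0\tau)\,\Phi_\tau(x).$$

Indeed, if $x\le1/(4C_0)$, the left side is at most $\Phi_{\tau/2}(x/2)=\Phi_\tau(x)$. Otherwise the right side is at least $1$. Take $\tau_t=2^{-t}$. Then (2) and (23) give

$$\mathbb E[\Phi_{\tau_{t+1}}(L_{t+1})\mid B_t]\le(1+4C_0\tau_t)\,\Phi_{\tau_t}(L_t).$$

The product of these factors is at most $e^{8C_0}$, however large $J$ is. Also $\Phi_1(x)\le x$, and $\Phi_{\tau_J}(x)\ge x/5$ on $[0,4]$. Therefore

$$\mathbb E[L_J]\le5e^{8C_0}\,\mathbb E[L_0]\le CL(\theta,B).$$

On the other hand, $\varphi_Jr\le1$, and $|1-e^{\sqrt{-1}x}|^2\ge x^2/2$ for $|x|\le1$. So, whatever the basis $B_J$ is,

$$L_J\ge\frac{\varphi_J^2}{2m^2}\,\Omega\ge\frac{c}{r^2}\,\Omega .$$

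This proves the lemma for such $\theta$.

If $\delta=\operatorname{dist}(\theta,\frac\pi2\mathbb Z)$ lies in $(0,\pi/8)$, put $q=\lceil\pi/(8\delta)\rceil$. The first case applies to $q\theta$. Moreover $L(q\theta,B)\le q^2L(\theta,B)$ and $q^{-2}\ge c\sin^2(2\theta)$. If $\delta=0$, there is nothing to prove. □

4.5. *Proof of Theorem 1.* Let $\pi$ be a nontrivial irreducible representation of $SO(n_0)$. Its Casimir operator $\sum_{i<j}|\pi(X_{ij})|^2$, formed from the coordinate planes, is a scalar. This scalar is at least $r^2$. Average Lemma 1 over all ways of splitting the coordinates into two halves. We conclude that, in every unitary representation of $SO(n_0)$,

$$\operatorname{avg}_{i\ne j}|1-R(i,j,\theta)|^2\ge c\sin^2(2\theta)\,(1-P), \tag{24}$$

where $P$ is the projection onto the invariant vectors.

Now work in $L^2(SO(n))$. Let $P_{ij}$ denote averaging over the rotations of the $(i,j)$ plane, so that $K=\operatorname{avg}P_{ij}$. We have

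$$1\mp K_\rho=\frac12\int\operatorname{avg}_{i\ne j}|1\mp R(i,j,\theta)|^2\,d\rho(\theta).$$

Apply (24) to each set of $n_0$ coordinates, and note that $1-P\ge1-P_{ij}$ for $i,j$ in that set. Averaging over the sets gives $1-K_\rho\ge c\sigma(\rho)(1-K)$. The gap of $K$ exceeds $1/(2n)$ [7, 19], so $1-K_\rho\ge c\sigma(\rho)/n$ on $L^2_0$.

To control the bottom of the spectrum, let $f$ be a unit vector in a nontrivial irreducible representation $\pi$ of $SO(n_0)$. The invariant part of $f\otimes\bar f$ has squared norm $1/\dim\pi\le1/2$. Also

$$\|gf\otimes\overline{gf}-f\otimes\bar f\|\le2\|gf+f\|.$$

Applying (24) to $\pi\otimes\bar\pi$ gives $\operatorname{avg}|1+R(i,j,\theta)|^2\ge c\sin^2(2\theta)$. This is also true in the trivial representation. Averaging over sets of coordinates again,

$$1+K_\rho\ge c\sigma(\rho). \tag{25}$$

The lower bound on $1-\|K_\rho\|_{L^2_0}$ follows.

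For the upper bound, use the test function $Q=\sum_ix_i^4$ of [7], where $x$ is the first column of the matrix. In polar coordinates $(s,\omega)$ on the $(i,j)$ plane, $x_i^4+x_j^4=s^4(3+\cos4\omega)/4$. Since $1-\cos4\theta=2\sin^2(2\theta)$, we get

$$(1-K_\rho)Q=2\sigma(\rho)(1-K)Q=\frac{(n+2)\sigma(\rho)}{n(n-1)}\Big(Q-\frac3{n+2}\Big).$$

This exhibits the required eigenvalue. □

**5. Mixing in transportation cost.** We now prove Theorem 2. Write $\sigma=\sigma(\rho)$, $N=\binom n2$ and $\lambda=\ln(n/\varepsilon)$. The diameter of $SO(n)$ is at most $\pi\sqrt n$ [21], Section 4.4.

5.1. *Smoothing the initial law.* Let $k=\lceil C_1(n/\varepsilon)^5\rceil$ for a large constant $C_1$. Let $Y$ be a random element of $SO(n)$ with density

$$Z^{-1}\Big(1-\frac{\|y-\mathrm{id}\|_{\rm hs}^2}{4n}\Big)^k.$$

This is a polynomial of degree at most $k$ in the entries of $y$. By the Bishop–Gromov inequality, a ball of radius $k^{-1/2}$ has measure at least $(\pi\sqrt{nk})^{-N}$. Hence $Z\ge\frac12(\pi\sqrt{nk})^{-N}$. Since $D\le\frac\pi2\|\cdot\|_{\rm hs}$, we have

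$$\mathbb P(D(Y,\mathrm{id})>\varepsilon/4)\le Z^{-1}e^{-k\varepsilon^2/(160n)}.$$

For large $C_1$, this gives $\mathbb E[D(Y,\mathrm{id})^2]\le\varepsilon^2/4$.

Multiply the walk on the right by an independent copy of $Y$. At every time, this moves its law by at most $\varepsilon/2$ in $W_{D,2}$. The new walk has density $F_t=K_\rho^tF_0$, a nonnegative polynomial of degree at most $k$, and $F_0\le e^{Cn^2\lambda}$. By the diameter bound, it suffices to have

$$\|F_t-1\|_1\le\varepsilon^2/(4\pi^2n).$$

Theorem 1 gives this for $t\ge Cn^3\lambda/\sigma$.

5.2. *Entropy decay.* For a density $F$, let $\operatorname{Ent}F=\int F\ln F$. We index coordinate planes by $e$. We first show that

$$\operatorname{Ent}F\le\sum_e(\operatorname{Ent}F-\operatorname{Ent}P_eF), \tag{26}$$

using the heat flow method of Carlen, Lieb and Loss [8].

Let $X_e$ be the vector field generating the rotations of the plane $e$, and put $\mathcal I_e(F)=\int|X_eF|^2/F$. The heat flow $F^{(s)}$ generated by $\sum_eX_e^2$ commutes with each $P_e$, and

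$$\operatorname{Ent}F=\int_0^\infty\sum_e\mathcal I_e(F^{(s)})\,ds.$$

The functional $\sum_{e'\ne e}\mathcal I_{e'}$ is convex and invariant under the rotations of $e$, so $P_e$ does not increase it. Also $\mathcal I_e(P_eF)=0$. Thus $\operatorname{Ent}F-\operatorname{Ent}P_eF\ge\int_0^\infty\mathcal I_e(F^{(s)})\,ds$, and summing over $e$ gives (26).

Let $F$ now be a polynomial density of degree at most $k$. On each orbit of the rotations of $e$, it is a nonnegative trigonometric polynomial of degree at most $k$. Hence $F\le(2k+1)P_eF$. On $[0,2k+1]$ we have $x\ln x-x+1\le C\lambda(\sqrt x-1)^2$. Using also $\sqrt{P_eF}\ge P_e\sqrt F$, we find

$$\operatorname{Ent}F-\operatorname{Ent}P_eF\le C\lambda\int\big(\sqrt F-\sqrt{P_eF}\big)^2\le2C\lambda\big\langle(1-P_e)\sqrt F,\sqrt F\big\rangle.$$

Together with (26), this gives $\operatorname{Ent}F\le Cn^2\lambda\langle(1-K)\sqrt F,\sqrt F\rangle$.

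Finally, we argue as in Miclo [20]. By Jensen's inequality, $\mathbb E[U\ln(U/\mathbb EU)]\ge\mathbb EU-(\mathbb E\sqrt U)^2$ for any random variable $U\ge0$. Apply this to the value of $F$ after one step, and integrate over the starting point. By Theorem 1 and (25), $1-K_\rho^2\ge c\sigma^2(1-K)$. Therefore

$$\operatorname{Ent}F-\operatorname{Ent}K_\rho F\ge\big\langle(1-K_\rho^2)\sqrt F,\sqrt F\big\rangle\ge\frac{c\sigma^2}{n^2\lambda}\operatorname{Ent}F.$$

Since $\operatorname{Ent}F_0\le Cn^2\lambda$, Pinsker's inequality gives the required $L^1$ bound for $t\ge Cn^2\lambda^2/\sigma^2$. □

**6. Spectral gaps for other groups.** We prove Theorem 3. In both cases $\Gamma_0=\Gamma\cap SO(n)$ is dense in $SO(n)$. In case (i), this is because its closure contains all coordinate rotations.

Split the coordinates into two sets whose sizes differ by at most one. Let $\mathcal O$ be the $\Gamma$-orbit of a coordinate vector. It is invariant under signed permutations, and the reflection along each of its elements belongs to $\Gamma$. By density, $\mathcal O$ contains a vector

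$$v=\cos\chi\,e+\sin\chi\,f,\qquad4\chi\notin\tfrac\pi2\mathbb Z,$$

where $e$ and $f$ are unit vectors supported on the first and second sets. In case (i), we can take $v$ to have at most $k$ nonzero coordinates.

We claim that $e$ has $m$ mutually orthogonal images $e_1,\dots,e_m$ under signed permutations of the first set, and that $f$ has $m$ such images $f_1,\dots,f_m$ in the second. In case (i), there is room for images with disjoint supports.

In case (ii), each set has size divisible by $2^m$. Consider the signed permutation matrices

$$J_l=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(l-1)}\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix}\otimes\mathrm{id},\qquad1\le l\le m.$$

They are antisymmetric and they anticommute, so $J_l^\dagger J_{l'}$ is antisymmetric for $l\ne l'$. We may therefore take $e_l=J_le$ and $f_l=J_lf$.

All the vectors $\cos\chi\,e_i\pm\sin\chi\,f_a$ lie in $\mathcal O$. The product of the two corresponding reflections, in a suitable order, is $R(e_i,f_a,4\chi)$. So these rotations belong to $\Gamma_0$.

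The adjoint representation of $SO(n)$ is irreducible and $\Gamma_0$ is dense. Hence there are finitely many $\gamma\in\Gamma_0$ such that the elements $\gamma X(e_i,f_a)\gamma^{-1}$ span the Lie algebra. Let $S$ consist of the corresponding rotations $\gamma R(e_i,f_a,4\chi)\gamma^{-1}$.

Let $\pi$ be a nontrivial irreducible representation of $SO(n)$. Apply Lemma 1 to its restriction to the rotations of the span of the $e_i$ and $f_a$, conjugate by each $\gamma$, and add. We obtain

$$\sum_{g\in S}|1-\pi(g)|^2\ge\frac{c'}{r^2}\sum_{\gamma,i,a}|\pi(\gamma X(e_i,f_a)\gamma^{-1})|^2,$$

with $c'>0$ independent of $\pi$. By the spanning property and the Cauchy–Schwarz inequality, the sum on the right dominates a fixed positive multiple of the Casimir operator. That operator is a scalar not smaller than $r^2$. The left side is thus bounded below uniformly in $\pi$. □

**7. Final remarks.**

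- We have not computed $n_0$, because Theorem 4 is proved by compactness. It is natural to expect Theorem 1 to hold for all $n\ge3$. The case $n=3$, like the conjecture of [11], remains open. Our argument needs many commuting generators and does not apply there.

- Theorem 4 cannot be replaced by property (T). For transcendental $e^{\sqrt{-1}\theta}$, the group generated by the $R(i,j,\theta)$ has representations approaching the trivial one, obtained by letting the angle tend to zero. Differentiating in the angle also produces nonzero cocycles at every angle. These are the three-dimensional pieces found in Section 3.4, and they are the reason for using a word that is small at all angles simultaneously.

- We expect that one or both logarithms of $n$ can be removed from the first bound in Theorem 2. The case $\theta=\pi/4$ is of particular interest for the fast dimension reduction scheme proposed by Ailon and Chazelle [1].
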